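# A proof of the Krzyż conjecture: the higher-order Schwarz lemma for zero-free functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(z)=\sum a_kz^k$ be holomorphic in the unit disc, with $0<|f|\le 1$. We prove that $|a_n|\le 2/e$ for every $n\ge1$, with equality only for rotations of $\exp\big(-\frac{1+z^n}{1-z^n}\big)$. This was conjectured by Krzyż in 1968. We deduce higher-order Schwarz–Pick inequalities and sharp coefficient bounds for zero-free functions of several variables.

## 1. Introduction

The higher-order Schwarz–Pick lemma of Dai, Chen and Pan [5] rests on one principle: the $n$th Taylor coefficient of a map into a disc or ball obeys the same bound as the first. It is proved by averaging over the $n$th roots of unity, which requires a convex target. For the punctured disc, averaging is not available. The assertion that the bound for the first coefficient nevertheless holds for all coefficients is the Krzyż conjecture [10].

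Let $\mathcal B$ be the class of holomorphic functions $f(z)=\sum a_kz^k$ on the unit disc $\mathbb D$ with $0<|f|\le1$, and put
$$F(z)=\exp\Big(-\frac{1+z}{1-z}\Big)=\frac1e-\frac2e z+\cdots .$$

**Theorem 1.** *If $f\in\mathcal B$ and $n\ge1$, then $|a_n|\le 2/e$. Equality holds if and only if $f(z)=\alpha F(\beta z^n)$ with $|\alpha|=|\beta|=1$.*

**Previous results.** The cases $n=1,2$ are classical. The case $n=3$ is due to Hummel, Scheinberg and Zalcman [8], $n=4$ to Tan [18] and Brown [4], and $n=5$ to Samaris [17]. Computer-assisted proofs for $n=6$ and $n=7$ were given in 2026 by Wikström [19] and Xie [20].

For general $n$, Horowitz [7] proved $|a_n|\le0.9998\ldots$, and Ermers [6] lowered this to $0.9991\ldots$. Extremal functions are singular inner functions with at most $n$ atoms [8]. The work of Agler and McCarthy [1], with the entropy inequality of Lei and Zhang [12], gives the conjecture under the hypothesis that an extremal function has exactly $n$ atoms. See [2, 13, 14, 15] for further background and related results.

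Krushkal has announced a proof by a different method in preprints beginning with [11], but the subsequent literature treats the conjecture as open. Our proof uses none of these results, except for the finiteness of the number of atoms, which we reprove.

Theorem 1 gives zero-free versions of the inequalities in [5].

**Corollary 2.** *(a) Let $f=\sum a_\nu z^\nu$ be holomorphic on a bounded complete Reinhardt domain $\mathcal R\subset\mathbb C^d$, with $0<|f|\le1$. Then for every multi-index $\nu\neq0$ we have the sharp bound*
$$|a_\nu|\,\sup_{\mathcal R}|z^\nu|\le 2/e .$$
*On the unit ball this reads $|a_\nu|\le\frac2e\sqrt{|\nu|^{|\nu|}/\nu^\nu}$.*

*(b) Let $\mathcal R$ be the unit ball, $z\in\mathcal R$, $|\beta|=1$ and $R=(1-|z|^2+|\langle z,\beta\rangle|^2)^{1/2}$. Then for $k\ge1$,*
$$\Big|\frac{d^k}{d\lambda^k}f(z+\lambda\beta)\Big|_{\lambda=0}\le\frac2e\,k!\,\frac{R\,(R+|\langle z,\beta\rangle|)^{k-1}}{(1-|z|^2)^k}.$$
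*Equality is attained at $z=0$ for every $k$ and $\beta$.*

Higher-order estimates for the same class in terms of $|f(z)|$ were recently obtained in [16].

**Outline.** In Section 2 we show that, for a suitable extremal function, $f(z)/z^n$ has a critical point on the circle between any two atoms. The reason is that a critical point off the circle forces $a_n$ to satisfy a degenerate elliptic equation in the parameters, and Hopf's maximum principle then applies.

For such functions, Section 3 expresses $-\frac12\operatorname{Re}a_n$ as the mean of the solution $u$ of a linear equation on a union of intervals. Sections 4 and 5 show that the solution $v$ belonging to $F(z^n)$ is a supersolution for every union of intervals. Hence $u\le v$, and $v$ has mean $1/e$.

Throughout, $n\ge 1$ is fixed and $\mathbb H$ is the upper half-plane.

## 2. Reduction to separated functions

Call $f$ *atomic* if
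$$f(z)=\exp\Big(-i\gamma-\sum_{j=1}^N\lambda_j\frac{\zeta_j+z}{\zeta_j-z}\Big),\qquad \zeta_j=e^{ix_j/n},$$
where $N\ge1$, $\gamma\in\mathbb R$, $\lambda_j>0$ and $x_1<\dots<x_N<x_1+2\pi n$. With $z=e^{ix/n}$ we have
$$z^{-n}f(z)=e^{-i\chi(x)},\qquad \chi(x)=x+\gamma+\sum_{j=1}^N\lambda_jC_j(x),\qquad C_j(x)=\cot\frac{x-x_j}{2n}.\tag{2.1}$$
Extend the indices by $x_{j+N}=x_j+2\pi n$ and $\lambda_{j+N}=\lambda_j$. Then
$$\chi'(x)=1-\sum_{j\in\mathbb Z}\frac{2n\lambda_j}{(x-x_j)^2}.\tag{2.2}$$
Call $f$ *separated* if it is atomic and $\chi'$ has a zero in every interval $(x_j,x_{j+1})$.

Let $M_n=\sup_{\mathcal B}|a_n|\ge2/e$, and let
$$\mathcal E=\{f\in\mathcal B:-\operatorname{Re}a_n=M_n\}.$$
By the theorems of Montel and Hurwitz, $\mathcal E$ is nonempty and compact. The functional $T(f)=-\log|f(0)|$ is continuous on $\mathcal E$. For atomic $f$ it equals $\sum_{j=1}^N\lambda_j$.

**Lemma 3** ([8]). *Every $f\in\mathcal E$ is atomic.*

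*Proof.* Put $K_\zeta(z)=\frac{\zeta+z}{\zeta-z}$ and write $f=\exp(-i\gamma-\int K_\zeta\,d\mu(\zeta))$, where $\mu$ is a positive measure on the circle. Since $f$ is not constant, $\mu\ne0$. The variation $fe^{-\varepsilon K_\zeta}$, $\varepsilon>0$, shows that
$$\Theta(\zeta):=-\operatorname{Re}\Big(a_n+2\sum_{k=1}^na_{n-k}\bar\zeta^{\,k}\Big)\ge0\qquad(|\zeta|=1).$$
The two-sided variation $f^{1+\varepsilon}$ shows that $\int\Theta\,d\mu=0$. Since $\Theta$ is a nonzero trigonometric polynomial, $\mu$ has finite support. ∎

Now regard $\chi$, $a_n$ and $T$ as functions of the parameter
$$p=(\gamma,\lambda_1,\dots,\lambda_N,x_1,\dots,x_N).$$
For a constant vector $Z\in\mathbb C^{2N+1}$, let $\partial_Z=\sum Z_k\,\partial/\partial p_k$. Thus $\partial_Z\partial_{\bar Z}=\partial_{\operatorname{Re}Z}^2+\partial_{\operatorname{Im}Z}^2$. Primes denote derivatives in $x$. The next lemma uses a variation in the spirit of Schiffer's interior variation, with its pole at a critical point.

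**Lemma 4.** *Suppose that, at the parameter $p$, we have $\chi'(c)=0$ for some $c\in\mathbb H$. Then there are $Z\in\mathbb C^{2N+1}$ and $Y\in\mathbb R^{2N+1}$, depending continuously on such pairs $(p,c)$, for which*
$$(\partial_Z\partial_{\bar Z}-\partial_Y)\,a_n=0\quad\text{and}\quad\partial_ZT=1\qquad\text{at }p.$$

*Proof.* Let $\mathcal V$ be the space of rational functions of $z=e^{ix/n}$ whose only poles on the Riemann sphere are at the $\zeta_j$, of order at most two. The functions $1,C_j,C_j'$ form a basis of $\mathcal V$, and
$$\partial_Z\chi=Z_\gamma+\sum_j\big(Z_{\lambda_j}C_j-\lambda_jZ_{x_j}C_j'\big).\tag{2.3}$$
So $Z\mapsto\partial_Z\chi$ is an isomorphism onto $\mathcal V$. Real vectors correspond to functions that are real for real $x$.

Put $Q(x)=\cot\frac{x-c}{2n}$ and $Q^*(x)=\cot\frac{x-\bar c}{2n}$. As a function of $z$, each has one simple pole. The two poles are distinct, and $\chi'$ vanishes at both. Hence $Q\chi'$, $Q^*\chi'$ and $QQ^*\chi'$ all belong to $\mathcal V$.

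Define $Z$ by $\partial_Z\chi=Q\chi'$. Then $\partial_{\bar Z}\chi=Q^*\chi'$. Comparing double poles in (2.3) gives $Z_{x_j}=-Q(x_j)$. Letting $x\to\pm i\infty$ gives $Z_\gamma\mp i\sum Z_{\lambda_j}=\mp i$. Therefore $\partial_ZT=\sum Z_{\lambda_j}=1$.

Modulo $\mathcal V$, both $\partial_Z\partial_{\bar Z}\chi$ and $(QQ^*\chi')'$ equal $\sum_j\lambda_j|Q(x_j)|^2C_j''$. Both are real for real $x$. Hence there is a unique real $Y$ with
$$\partial_Y\chi=\partial_Z\partial_{\bar Z}\chi-(QQ^*\chi')'.$$
The vectors $Z$ and $Y$ are continuous in $(p,c)$, and
$$(\partial_Z\partial_{\bar Z}-\partial_Y)e^{-i\chi}=-e^{-i\chi}\big(QQ^*\chi'^2+i(QQ^*\chi')'\big)=-i\big(e^{-i\chi}QQ^*\chi'\big)'.$$
By (2.1), $a_n$ is the mean of $e^{-i\chi}$ over a period of the line $\operatorname{Im}x=1$. The right side is the derivative of a periodic function, so its mean is zero. ∎

**Proposition 5.** *If $f\in\mathcal E$ maximizes or minimizes $T$ on $\mathcal E$, then $f$ is separated.*

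*Proof.* Suppose not, and let $p_0$ be the parameter of $f$. As a rational function of $z$, $\chi'$ has $N$ double poles and equals $1$ at $0$ and $\infty$. So it has $2N$ zeros per period, counted with multiplicity. By (2.2), $\chi'''<0$ on each $(x_j,x_{j+1})$, so each of these intervals contains at most two zeros. One of them contains none. Hence $\chi'$ has a nonreal zero, and by symmetry a zero in $\mathbb H$.

Let $\mathcal U$ be a small closed ball centred at $p_0$. By Hurwitz's theorem, for each $p\in\mathcal U$ we can choose a zero $c(p)$ of $\chi'$ in a fixed compact subset of $\mathbb H$. Lemma 4 gives vectors $Z(p)$ and $Y(p)$ that are bounded on $\mathcal U$. Let $\mathcal L$ be the operator that acts at $p$ as $\partial_{Z}\partial_{\bar Z}-\partial_{Y}$, with the vectors frozen at $Z(p),Y(p)$. Its coefficients are real and bounded, and it annihilates $\Phi=-\operatorname{Re}a_n$.

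We now use Hopf's barrier. Put
$$\rho(p)=\pm\big(T(p)-T(p_0)\big)-|p-p_0|^2,$$
with the sign $+$ if $f$ maximizes $T$ and $-$ otherwise. After shrinking $\mathcal U$, we have $|\partial_Z\rho|\ge\frac12$ on $\mathcal U$. For large $\Lambda$,
$$\mathcal Le^{\Lambda\rho}=e^{\Lambda\rho}\big(\Lambda^2|\partial_Z\rho|^2+\Lambda\,\mathcal L\rho\big)>0\quad\text{on }\mathcal U.$$
Let $\Psi=\Phi+\varepsilon(e^{\Lambda\rho}-1)$ with $\varepsilon>0$. Where $\rho<0$, we have $\Psi<M_n$. On the compact set $\partial\mathcal U\cap\{\rho\ge0\}$ we have $\pm(T-T(p_0))>0$, so $\Phi<M_n$ there by the choice of $f$.

For small $\varepsilon$ it follows that $\Psi<M_n=\Psi(p_0)$ on all of $\partial\mathcal U$. So $\Psi$ has an interior maximum, at which $\mathcal L\Psi\le0$. This contradicts $\mathcal L\Psi>0$. ∎

## 3. A linear equation for separated functions

### Slit planes

For a bounded open interval $I=(a,b)$, let $S_I=\mathbb C\setminus(\mathbb R\setminus I)$. For a bounded continuous function $g$ on $\mathbb R$, let $P_Ig$ be the bounded harmonic function on $S_I$ with boundary values $g$ on both sides of the slits. For $s\in I$, put $A=s-a$ and $B=b-s$. Then
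$$P_Ig(s)=\int_0^\infty k_{B,A}(t)\,g(a-t)\,dt+\int_0^\infty k_{A,B}(t)\,g(b+t)\,dt,\tag{3.1}$$
where
$$k_{A,B}(t)=\frac{\sqrt{AB}}{\pi\,(t+B)\sqrt{t(t+A+B)}},\qquad\int_0^\infty(k_{A,B}+k_{B,A})\,dt=1 .$$
Indeed, $w\mapsto1/(w-s)$ maps $S_I$ onto the complement of $[-1/A,1/B]$ in the sphere, where harmonic measure at $\infty$ is the arcsine law.

**Lemma 6.** *Let $U$ be harmonic on $S_I$, and continuous up to $\mathbb R$ from above and from below. Let $u$ be its boundary function from above, and suppose its boundary function from below vanishes outside $I$. Suppose that $U$ is bounded in the lower half-plane, and that $U-\kappa\operatorname{Re}\cos w$ is bounded in $\mathbb H$ for some constant $\kappa$. Then*
$$2u-\kappa\cos=P_I(u-\kappa\cos)\quad\text{on }I.$$

*Proof.* The function
$$h(w)=U(w)+U(\bar w)-\kappa\operatorname{Re}\cos w\tag{3.2}$$
is bounded and continuous on $\mathbb C$, and harmonic on $S_I$. It equals $u-\kappa\cos$ on $\mathbb R\setminus I$ and $2u-\kappa\cos$ on $I$. ∎

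### The inverse of $\chi$

Let $f$ be separated. The domain $\Omega$ below is the periodic analogue of one used by Biane [3] for free convolution. For $x=\xi+i\eta$,
$$\operatorname{Im}\chi(x)=\eta\,(1-W(x)),\qquad W(x)=\sum_{j\in\mathbb Z}\frac{2n\lambda_j}{|x-x_j|^2}.$$
As $\eta$ increases from $0$ to $\infty$, $W$ decreases strictly to $0$. If $1<W(\xi)\le\infty$, let $y(\xi)>0$ solve $W(\xi+iy)=1$. Otherwise put $y(\xi)=0$. The function $y$ is continuous and periodic.

On the real axis, $W=1-\chi'$ is convex between consecutive poles, and it takes the value $1$ there because $f$ is separated. So $\{y>0\}$ is a disjoint union of bounded open intervals $J_j$, and $x_j$ is the only pole in $\overline{J_j}$. Put
$$\Omega=\{\eta>y(\xi)\},\qquad\Gamma_j=\{\xi\in J_j,\ \eta=y(\xi)\},\qquad D_j=\{\xi\in J_j,\ 0<\eta<y(\xi)\}.$$

**Lemma 7.** *(a) The function $\chi$ maps $\Omega$ conformally onto $\mathbb H$. The inverse $X$ extends to a homeomorphism of the closures, and $X(w)-w$ is bounded and $2\pi n$-periodic. The sets $I_j=\chi(\Gamma_j)$ are disjoint bounded open intervals, and $X$ is real on $\mathbb R\setminus\bigcup I_j$.*

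*(b) The map $X$ continues across $I_j$ to a conformal map $X_j$ of $S_{I_j}$ onto $\Omega\cup\Gamma_j\cup D_j$. In the lower half-plane, $X_j$ is bounded, is continuous up to $\mathbb R$, and tends to $x_j$ at infinity. Moreover $X_j(s-i0)\in\overline{J_j}$ for $s\in\mathbb R\setminus I_j$.*

*Proof.* On $\Omega$ we have $\operatorname{Im}\chi>0$, and on $\partial\Omega$ we have $\operatorname{Im}\chi=0$. Since $\overline\Omega$ stays away from the poles, $\chi(x)-x$ is bounded on it. So $\chi:\Omega\to\mathbb H$ is proper. All preimages of a point with large imaginary part lie in a half-plane on which $\operatorname{Re}\chi'>0$, and $\chi$ is injective there. Hence the degree is one.

Similarly, $\chi$ maps $D_j$ properly to the lower half-plane. The degree is one because $\overline{D_j}$ contains just one pole, which is simple.

By Carathéodory's theorem, both maps are homeomorphisms of the closures in the sphere. It follows that $\chi$ is a holomorphic bijection of the open set $\Omega\cup\Gamma_j\cup D_j$ onto $S_{I_j}$. All the assertions follow. ∎

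With $z=e^{ix/n}$, define
$$V(x)=\frac12\operatorname{Re}\sum_{k=1}^n\big(a_{n-k}z^{-k}-\overline{a_{n-k}}\,z^k\big),\qquad u(s)=V(X(s))\quad(s\in\mathbb R).$$
The function $V$ is harmonic on $\mathbb C$ and vanishes on $\mathbb R$. It is not identically zero, since $a_0\neq0$.

**Proposition 8.** *The function $u$ is continuous and $2\pi n$-periodic, and its mean is $-\frac12\operatorname{Re}a_n$. It vanishes outside $\bigcup I_j$, and for each $j$,*
$$2u-\cos=P_{I_j}(u-\cos)\quad\text{on }I_j.\tag{3.3}$$

*Proof.* Continuity, periodicity and the vanishing follow from Lemma 7(a). Since $\cos\chi=\frac12(z^{-n}f+z^n/f)$, we have
$$V(x)-\operatorname{Re}\cos\chi(x)\to-\tfrac12\operatorname{Re}a_n\qquad(\operatorname{Im}x\to+\infty).$$
Thus $V(X(w))-\operatorname{Re}\cos w$ is a bounded periodic harmonic function on $\mathbb H$. Its limit at $i\infty$ is the mean of its boundary function $u-\cos$, which gives the mean of $u$. Equation (3.3) is Lemma 6 with $U=V\circ X_j$ and $\kappa=1$. ∎

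## 4. The model function

In this section we apply Section 3 to $f(z)=F(z^n)$. For every $n$,
$$\chi(x)=x+\cot\frac x2,\qquad\chi'(x)=\frac{\cos x}{\cos x-1},\qquad V(x)=\frac1e\operatorname{Im}\sin x.$$
This $f$ is separated. Index the poles by $x_j=2\pi j$. Then $J_0=(-\pi/2,\pi/2)$ and
$$I_0=(-r,r),\qquad r=1+\pi/2.$$
From now on, $v$ denotes the function $u$ belonging to this $f$, and
$$g=v-\cos .$$

We have $\cot\frac x2=\frac{\sin\xi-i\sinh\eta}{\cosh\eta-\cos\xi}$. So for $|\xi|<\pi/2$, the quantities $y=y(\xi)$ and $s=\chi(\xi+iy)$ satisfy
$$\cos\xi=\cosh y-\frac{\sinh y}{y},\qquad s=\xi+\frac{y\sin\xi}{\sinh y},\qquad v(s)=\frac1e\cos\xi\,\sinh y.\tag{4.1}$$
The function $\cosh y-\frac{\sinh y}y$ is increasing for $y>0$, as its power series shows. So $y(\xi)$ decreases on $[0,\pi/2]$, and it vanishes on $[\pi/2,\pi]$. By Lemma 7, $\xi\mapsto\chi(\xi+iy(\xi))$ is an increasing homeomorphism of $[0,\pi]$.

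It follows that $v$ is even and $2\pi$-periodic, positive and decreasing on $[0,r)$, and zero on $[r,\pi]$. By Proposition 8, both $v$ and $g$ have mean $1/e$.

**Lemma 9.** *The function $g$ has the following properties.*

*(a) It is of class $C^1$ on $\mathbb R$ and strictly increasing on $[0,\pi]$.*

*(b) $g(\pi/2)<1/e$.*

*(c) For $0<c<r$, the improper integral $\displaystyle\int_0^\infty\frac{g'(c+t)}{\sqrt{t(t+2c)}}\,dt$ is positive.*

*(d) For every open interval $J\subset(-\pi,\pi)$, we have $P_Jg\le g+v$ on $J$.*

*Proof.* (a) Let $G(w)=e^{-1}\sin X(w)-i\cos w$ on $\mathbb H$. Then $\operatorname{Im}G$ is bounded, periodic and harmonic, with boundary function $g$. Hence $G'(w)=O(e^{-\operatorname{Im}w})$ as $\operatorname{Im}w\to\infty$. The formula for $\chi'$ gives $(\sin X)'=\cos X-1$, so
$$G'(w)=e^{-1}(\cos X(w)-1)+i\sin w .$$
This is continuous on $\overline{\mathbb H}$. Thus $g\in C^1$, and on $\mathbb R$ we have $G'=\sigma+ig'$, where
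$$\sigma(s)=e^{-1}\operatorname{Re}(\cos X(s)-1)=e^{-1}\big(\cos\xi\,\cosh y(\xi)-1\big).$$
The function $\sigma$ is even and strictly decreasing on $[0,\pi]$, and $g'$ is its conjugate function. At each $c\in(0,\pi)\setminus\{r\}$, $\sigma$ is smooth, and
$$g'(c)=\frac{\sin c}{\pi}\int_0^\pi\frac{\sigma(s)-\sigma(c)}{\cos s-\cos c}\,ds>0 .$$

(b) Take $y=5/4$ and $\xi>0$ in (4.1). Since $\sinh y=1.6019\ldots$ and $\cosh y=1.8884\ldots$, we have $0.6<\cos\xi<0.61$. Therefore
$$\frac{y\sin\xi}{\sinh y}<\frac{1.25\cdot0.8}{1.6}=0.625<0.6+\frac{0.6^3}{6}<\arcsin(\cos\xi)=\frac\pi2-\xi .$$
So $0<s<\pi/2$, and $g(\pi/2)=v(\pi/2)\le v(s)<0.61\cdot1.61/e<1/e$.

(c) Apply Cauchy's theorem to $G'(w)\,dw/\sqrt{w^2-c^2}$ in the first quadrant. The large arc contributes nothing in the limit, by Jordan's lemma. On the imaginary axis the form is real, because $X$ is purely imaginary there. Taking imaginary parts gives
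$$\int_c^\infty\frac{g'(s)\,ds}{\sqrt{s^2-c^2}}=\int_0^c\frac{\sigma(s)\,ds}{\sqrt{c^2-s^2}}=\int_0^{\pi/2}\sigma(c\sin\theta)\,d\theta .$$
The last expression is strictly decreasing for $0<c\le r$, so it suffices to show that it vanishes at $c=r$.

By Lemma 7(b), the restriction of $X_0$ to the lower half-plane extends by reflection to a bounded holomorphic function $\widetilde X$ on $\widehat{\mathbb C}\setminus[-r,r]$, with $\widetilde X(\infty)=0$. The harmonic function $e^{-1}\operatorname{Re}(\cos\widetilde X-1)$ vanishes at $\infty$ and has boundary values $\sigma$ on both sides of $[-r,r]$. So the arcsine mean of $\sigma$ on $[-r,r]$ is zero, as required.

(d) Let $h$ be the function (3.2) for $U=V\circ X_0$ and $\kappa=1$. It is bounded and continuous on $\mathbb C$, symmetric about $\mathbb R$, and harmonic on $S_{I_0}$. On $\mathbb R$ it equals $g+v\mathbf 1_{I_0}\ge g$. For $r<|s|<\pi$, its upward normal derivative at $s$ is
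$$e^{-1}\big(\cos X_0(s+i0)-\cos X_0(s-i0)\big).$$
Both boundary values of $X_0$ are real, and $|X_0(s-i0)|\le\pi/2<|X_0(s+i0)|<\pi$. So this derivative is negative, and $h$ is superharmonic across the two segments $r<|s|<\pi$.

The points $\pm r$ are removable, since $h$ is continuous. Hence $h$ is superharmonic on $S_{(-\pi,\pi)}\supset S_J$. By the maximum principle for bounded functions, $P_Jg\le h$ on $S_J$. On $J$ we have $h=g+v$. ∎

## 5. The interval inequality

We now extend Lemma 9(d) to intervals of any length and position.

**Theorem 10.** *For every bounded open interval $I$,*
$$P_I(v-\cos)\le2v-\cos\quad\text{on }I.$$

The plan is to shrink $I$ into one period without decreasing $P_Ig$ at a given point. Put
$$E(A,B;c)=\int_0^\infty k_{A,B}(t)\,g(c+t)\,dt,\qquad E^*(A,B)=\max_{c\in\mathbb R}E(A,B;c).$$
Since $g$ is even, (3.1) reads
$$P_{(s-A,\,s+B)}\,g(s)=E(B,A;A-s)+E(A,B;B+s).\tag{5.1}$$

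The first lemma rests on Kaluza's theorem on reciprocal power series [9], whose short proof we include.

**Lemma 11.** *Let $k$ be positive, decreasing, log-convex and integrable on $(0,\infty)$, and put*
$$M=\max_c\int_0^\infty k(t)g(c+t)\,dt\Big/\int_0^\infty k(t)\,dt .$$
*If $\phi\ge0$ is bounded, continuous and nondecreasing, then for every $c$,*
$$\int_0^\infty\phi(t)k(t)\big(g(c+t)-M\big)\,dt\le0 .$$

*Proof.* Fix $\delta>0$. For $j\ge0$ put $t_j=(j+1)\delta$, $k_j=k(t_j)$ and $\phi_j=\phi(t_j)$. Define $p_1,p_2,\dots$ by $k_j=\sum_{i=1}^jp_ik_{j-i}$ for $j\ge1$. Then $p_1>0$, and log-convexity gives inductively
$$k_0p_{j+1}=\sum_{i=1}^jp_ik_{j-i}\Big(\frac{k_{j+1}}{k_j}-\frac{k_{j+1-i}}{k_{j-i}}\Big)\ge0 .$$
Define $b_j$ by $\sum\phi_jk_jz^j=(\sum b_jz^j)(\sum k_jz^j)$. Then $b_0=\phi_0\ge0$. Since $k_0/\sum k_jz^j=1-\sum p_iz^i$, for $j\ge1$ we get
$$k_0b_j=\sum_{i=1}^jp_ik_{j-i}(\phi_j-\phi_{j-i})\ge0 .$$
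In particular $\sum b_j=\sum\phi_jk_j/\sum k_j<\infty$. With $M_\delta=\max_c\sum k_jg(c+t_j)/\sum k_j$,
$$\sum_j\phi_jk_j\big(g(c+t_j)-M_\delta\big)=\sum_ib_i\sum_jk_j\big(g(c+i\delta+t_j)-M_\delta\big)\le0 .$$
Multiply by $\delta$ and let $\delta\to0$. The Riemann sums converge uniformly in $c$, because $k$ is decreasing and integrable and $g$ is bounded and uniformly continuous. In particular $M_\delta\to M$, and the lemma follows. ∎

**Lemma 12.** *If $A>0$, $B'\ge B>0$ and $c_1,c_2\in\mathbb R$, then*
$$E(B',A;c_1)+E(A,B';c_2)\le E(B,A;c_1)+E^*(A,B).$$
*Consequently $E^*(A,B)+E^*(B,A)$ is nonincreasing in each variable.*

*Proof.* The kernel $k=k_{A,B}$ satisfies the hypotheses of Lemma 11. Write
$$k_{B',A}-k_{B,A}=\phi_1k,\qquad k_{A,B'}=\phi_2k .$$
Since $\partial_\beta k_{\beta,A}(t)=\frac{\sqrt A}{2\pi\sqrt{\beta t}}\,(t+A+\beta)^{-3/2}$, we have
$$\phi_1(t)=\int_B^{B'}\frac{t+B}{t+A+\beta}\sqrt{\frac{t+A+B}{t+A+\beta}}\;\frac{d\beta}{2\sqrt{\beta B}},\qquad\phi_2(t)=\sqrt{\frac{B'}B}\;\frac{t+B}{t+B'}\sqrt{\frac{t+A+B}{t+A+B'}} .$$
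Both functions are nonnegative, bounded and nondecreasing. Since harmonic measure has total mass one, $\int(\phi_1+\phi_2)k=\int k$. Lemma 11 now gives
$$\int\phi_1k\,g(c_1+t)\,dt+\int\phi_2k\,g(c_2+t)\,dt\le M\int k\,dt=E^*(A,B).$$
This is the first assertion. The second follows by maximizing over $c_1,c_2$ and using symmetry. ∎

Next we show that, for short intervals, the maximum defining $E^*$ is attained at a unique point of $[0,\pi]$. We need one calculus fact.

**Lemma 13.** *Let $0<B\le L\le2\ell$, and put*
$$k(t)=\frac1{(t+B)\sqrt{t(t+L)}},\qquad d(t)=\frac1{\sqrt{t(t+\ell)}}-B\sqrt{L/\ell}\;k(t).$$
*Then $\omega=-d'/k$ is bounded and nondecreasing on $(0,\infty)$.*

*Proof.* Put $q=\sqrt{(t+L)/(t+\ell)}$ and $q_0=\sqrt{L/\ell}$. Direct differentiation gives
$$\omega=\omega_B:=\frac{(t+B)(2t+\ell)}{2t(t+\ell)}\,q-Bq_0\Big(\frac1{2t}+\frac1{2(t+L)}+\frac1{t+B}\Big).$$
Hence
$$\omega_B=\Big(1-\frac BL\Big)\omega_0+\frac BL\,\omega_L+Bq_0\Big(\frac1{t+L}-\frac1{t+B}\Big).$$
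The last term is bounded and nondecreasing, since $B\le L$. It remains to treat $\omega_0$ and $\omega_L$.

The function $\omega_0=q\,(t+\ell/2)/(t+\ell)$ is positive and bounded. By convexity of $1/x$ and $L\le 2\ell$,
$$\frac23\,\frac{\omega_0'}{\omega_0}=\frac{1/3}{t+L}+\frac{2/3}{t+\ell/2}-\frac1{t+\ell}\ge\frac1{t+(L+\ell)/3}-\frac1{t+\ell}\ge0 .$$

Next,
$$\omega_L=q^3+\frac{\ell\,(q^3-q_0^3)}{2t}-\frac{3\ell q_0^3}{2(t+L)} .$$
If $L=\ell$, this is clearly bounded and increasing. Otherwise substitute
$$\frac\ell t=\frac{q^2-1}{q_0^2-q^2},\qquad\frac\ell{t+L}=\frac{1-q^{-2}}{q_0^2-1}.$$
With $m(q)=q+q_0^2/(q+q_0)$, we obtain
$$\omega_L=q^3-\frac{q^2-1}2\,m(q)-\frac{3q_0^3(1-q^{-2})}{2(q_0^2-1)}.$$
This is bounded, since $q$ lies between $1$ and $q_0$. Moreover
$$\frac{d\omega_L}{dq}=3q^2-q\,m(q)-\frac{q^2-1}2\,m'(q)-\frac{3q_0^3}{q^3(q_0^2-1)},\qquad m'(q)>0 .$$

- If $L<\ell$, then $q$ increases with $t$, and $q_0<q<1$. So $m(q)\le\frac32q$, and $d\omega_L/dq>0$.
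- If $L>\ell$, then $q$ decreases with $t$, and $1<q<q_0\le\sqrt2$. So $m(q)\ge\frac32q$, and $d\omega_L/dq\le\frac32q^2-3<0$.

In both cases $\omega_L$ increases with $t$. ∎

**Lemma 14.** *Let $A\ge0$, $B>0$ and $L=A+B\le2\pi$, and let $k$ be as in Lemma 13. The function*
$$H(c)=\int_0^\infty k(t)\,g(c+t)\,dt$$
*attains its maximum over $\mathbb R$ at exactly one point $c^*(A,B)$ of $[0,\pi]$. If we put $c^*(A,0)=\pi$, then $c^*$ is continuous on the triangle $A,B\ge0$, $A+B\le2\pi$.*

*Proof.* The function $H$ is $2\pi$-periodic and of class $C^1$. The kernel $k$ is decreasing and strictly convex.

*Step 1: the maximum is attained in $[0,\pi]$.* Let $0\le c\le\pi$. By Lemma 9(a), $[-c,c]$ minimizes the integral of $g$ among intervals of length $2c$. So for every $\tau>0$,
$$\int_0^\tau\big(g(t+c)-g(t-c)\big)\,dt=\int_{\tau-c}^{\tau+c}g-\int_{-c}^cg\ge0 .$$
Integrating against $-k'(\tau)\,d\tau$ gives $H(c)\ge H(-c)$.

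*Step 2: $H'>0$ on $[0,\pi/2]$.* For such $c$, let $\Sigma(\tau)=\int_0^\tau(g(c+t)-g(c))\,dt$. The integrand is periodic, positive on $(0,2\pi-2c)$ and negative on $(2\pi-2c,2\pi)$. By Lemma 9(b), $\Sigma(2\pi)=2\pi(1/e-g(c))>0$. So $\Sigma>0$ on $(0,\infty)$. Two integrations by parts, with vanishing boundary terms, give $H'(c)=\int_0^\infty k''\,\Sigma\,dt>0$.

*Step 3: the maximum is not attained in $[\pi/2,r)$.* Suppose it is attained at such a point $c$, and put $M=H(c)/\int k$. Then
$$\int_0^\infty k(t)\,g'(c+t)\,dt=0,\qquad\int_0^\infty k(t)\big(g(c+t)-M\big)\,dt=0 .$$
Lemma 13 applies with $\ell=2c$, because $L\le2\pi\le2\ell$. The function $d$ is $O(\sqrt t)$ at $0$ and $O(1/t)$ at $\infty$. Using the two identities and integrating by parts, we get
$$\int_0^\infty\frac{g'(c+t)}{\sqrt{t(t+2c)}}\,dt=\int_0^\infty d(t)\,g'(c+t)\,dt=\int_0^\infty\big(\omega(t)-\omega(0+)\big)k(t)\big(g(c+t)-M\big)\,dt .$$
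The right side is at most $0$ by Lemma 11. This contradicts Lemma 9(c).

*Step 4: $H'$ is strictly decreasing on $[r,\pi]$.* The function $K(t)=\sum_{j\ge0}k(t+2\pi j)$ is strictly decreasing and convex, and $H'(c)=\int_0^{2\pi}K(t)g'(c+t)\,dt$. Since $g'$ is odd and periodic,
$$\begin{aligned}H'(c)={}&\int_0^{\pi-c}g'(c+t)\big[K(t)-K(2\pi-2c-t)\big]\,dt\\&-\int_0^cg'(t)\big[K(2\pi-c-t)-K(2\pi-c+t)\big]\,dt .\end{aligned}$$
Let $c$ increase in $[r,\pi]$. In the first integral, the range shrinks, and the two positive factors, $g'(c+t)=\sin(c+t)$ and the bracket, both decrease. In the second integral, the range grows, $g'\ge0$, and the bracket is positive and increases by convexity. This proves Step 4.

Steps 1–4 give existence and uniqueness of $c^*$.

*Continuity.* Where $B>0$, continuity of $c^*$ follows from uniqueness and dominated convergence. For fixed $\delta>0$, as $B\to0$,
$$\frac{\int_\delta^\infty k\,dt}{\int_0^\delta k\,dt}\le\frac{\int_\delta^\infty t^{-1/2}(t+B)^{-1}dt}{\int_0^\delta t^{-1/2}(t+B)^{-1}dt}\longrightarrow0$$
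uniformly in $A$. Hence $H/\int k\to g$ uniformly. By Lemma 9(a), $c^*(A,B)\to\pi$. ∎

**Proof of Theorem 10.** Let $s\in I$. We must show that $P_Ig(s)\le g(s)+v(s)$. By periodicity we may assume $|s|\le\pi$. If $|s|=\pi$, then $g(s)=\max g$ and the claim is clear.

So let $|s|<\pi$. Write $I=(s-A_1,s+B_1)$, and put
$$A_2=\min(A_1,\pi+s)>0,\qquad B_2=\min(B_1,\pi-s)>0 .$$
Let $[x]_0^b$ denote the point of $[0,b]$ nearest to $x$. By Lemma 14, the map
$$(A,B)\mapsto\Big(\big[c^*(B,A)+s\big]_0^{A_2},\ \big[c^*(A,B)-s\big]_0^{B_2}\Big)$$
is a continuous self-map of $[0,A_2]\times[0,B_2]$. By Brouwer's theorem it has a fixed point $(A,B)$.

We have $B>0$, because $c^*(A,0)-s=\pi-s>0$. Likewise $A>0$. Since $c^*\le\pi$, the fixed point satisfies
$$A=\min\big(A_1,\ c^*(B,A)+s\big),\qquad B=\min\big(B_1,\ c^*(A,B)-s\big).$$
Hence $E(B,A;A-s)=E^*(B,A)$ if $A<A_1$, and $E(A,B;B+s)=E^*(A,B)$ if $B<B_1$.

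Let $J=(s-A,s+B)\subset(-\pi,\pi)$. We claim that $P_Ig(s)\le P_Jg(s)$. This is trivial if $J=I$. In the other cases we use (5.1) and Lemma 12.

- If $A=A_1$ and $B<B_1$, then $P_Ig(s)\le E(B,A;A-s)+E^*(A,B)=P_Jg(s)$.
- If $A<A_1$ and $B=B_1$, the symmetric argument applies.
- If $A<A_1$ and $B<B_1$, then
$$P_Ig(s)\le E^*(B_1,A_1)+E^*(A_1,B_1)\le E^*(B,A)+E^*(A,B)=P_Jg(s).$$

Finally, $P_Jg(s)\le g(s)+v(s)$ by Lemma 9(d). ∎

## 6. Proof of Theorem 1

**Proposition 15.** *If $f$ is separated, then $-\operatorname{Re}a_n\le2/e$. Equality implies $f(z)=e^{ic}F(e^{-ic}z^n)$ for some real $c$.*

*Proof.* Let $u$, $I_j$, $X$ and $X_j$ belong to $f$, as in Section 3. Equation (3.3) and Theorem 10 give
$$2(u-v)\le P_{I_j}(u-v)\quad\text{on each }I_j .$$
Outside $\bigcup I_j$ we have $u-v=-v\le0$. Let $\mu$ be the maximum of the continuous periodic function $u-v$. If $\mu>0$, it is attained in some $I_j$, and then $2\mu\le\mu$, which is impossible. So $u\le v$. Taking means gives $-\frac12\operatorname{Re}a_n\le1/e$.

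Suppose equality holds. Then $u=v$. On $I_j$, the function $u=V\circ X_j$ is real-analytic. It does not vanish identically there, since otherwise $V$ would vanish on $\partial D_j$, hence on $D_j$, hence everywhere.

The zero set of $v$ is a union of nondegenerate closed intervals, so the open interval $I_j$ cannot meet it. Since $u=0$ outside $\bigcup I_j$, we conclude that $\bigcup I_j=\{v>0\}$. After reindexing, $I_j=(-r,r)+2\pi j$.

Let $X^*$ and $X_j^*$ be the maps of Lemma 7 for the model function. Put $\Delta=\operatorname{Im}(X-X^*)$ on $\mathbb R$. This continuous periodic function vanishes outside $\bigcup I_j$. Lemma 6, with $U=\operatorname{Im}(X_j-X_j^*)$ and $\kappa=0$, gives $2\Delta=P_{I_j}\Delta$ on $I_j$. So $2\max|\Delta|\le\max|\Delta|$, and $\Delta=0$.

The bounded holomorphic function $X-X^*$ on $\mathbb H$ is therefore a real constant $c$. Thus $\chi(x)=x-c+\cot\frac{x-c}2$, and (2.1) gives $f(z)=e^{ic}F(e^{-ic}z^n)$. ∎

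Now let $f\in\mathcal E$ maximize or minimize $T$ on $\mathcal E$. By Proposition 5, $f$ is separated. By Proposition 15, $M_n=2/e$ and $f(z)=e^{ic}F(e^{-ic}z^n)$. In particular $T(f)=1$.

So the maximum and the minimum of $T$ on $\mathcal E$ both equal $1$. Every $f\in\mathcal E$ therefore maximizes $T$, and has the form just found. Any $f\in\mathcal B$ with $|a_n|=2/e$ is a unimodular multiple of an element of $\mathcal E$. Conversely, each function $\alpha F(\beta z^n)$ has $|a_n|=2/e$. This proves Theorem 1. ∎

## 7. Proof of Corollary 2

(a) Choose an integer $b>|\nu|$ and put $N_j=b^d+b^{j-1}$ for $1\le j\le d$. Let $n=\sum N_j\nu_j$, so that $n<(|\nu|+1)b^d$. If a multi-index $\mu$ satisfies $\sum N_j\mu_j=n$, then $|\mu|\le|\nu|<b$. Uniqueness of base-$b$ expansions then gives $\mu=\nu$.

So for $z\in\mathcal R$, the function $\lambda\mapsto f(z_1\lambda^{N_1},\dots,z_d\lambda^{N_d})$ belongs to $\mathcal B$ and has $n$th coefficient $a_\nu z^\nu$. Theorem 1 gives the bound. It is attained by $F(z^\nu/\sup_{\mathcal R}|z^\nu|)$.

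(b) We follow the reduction in [5]. Let $h\in\mathcal B$ and $a\in\mathbb D$, and expand $h(\lambda)=\sum c_j\big(\frac{\lambda-a}{1-\bar a\lambda}\big)^j$. By Theorem 1, $|c_j|\le2/e$ for $j\ge1$. Hence
$$\frac{|h^{(k)}(a)|}{k!}=\frac1{(1-|a|^2)^k}\Big|\sum_{j=1}^k\binom{k-1}{j-1}c_j\bar a^{\,k-j}\Big|\le\frac2e\,\frac{(1+|a|)^{k-1}}{(1-|a|^2)^k}.$$
Apply this to $h(\lambda)=f\big(z+(R\lambda-\langle z,\beta\rangle)\beta\big)$ at $a=\langle z,\beta\rangle/R$, where $1-|a|^2=(1-|z|^2)/R^2$. This gives the inequality. At $z=0$, equality holds for $f(w)=F(\langle w,\beta\rangle^k)$. ∎
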